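# An invariance principle for random minors: Testability of polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed $d$, one can test whether a Boolean function is the sign of a real polynomial of degree $d$ with a number of queries that is polynomial in $1/\varepsilon$ and independent of the dimension. The tester is nonadaptive and has one-sided error. The result follows from a form of *universality*: up to a fixed power, the distance to the class of threshold functions survives a random identification of the variables that leaves only polynomially many of them.

## 1. Introduction

### 1.1. Overview

Write $\Omega_n=\{-1,1\}^n$, endowed with the uniform measure. A *polynomial threshold function* of degree $d$ is a function $\operatorname{sgn}p$ on $\Omega_n$, where $p$ is a real polynomial of degree at most $d$ and $\operatorname{sgn}0=1$. Adding a small constant, one may always assume that $p$ has no zero on the cube. We denote this class by $\mathscr P_d$, in any dimension. For $f:\Omega_n\to\{-1,1\}$, set
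$$\Delta_d(f)=\min_{g\in\mathscr P_d}P(f\ne g).$$
An *$\varepsilon$-tester* is a randomized algorithm that evaluates $f$ at points of its choice. With probability at least $2/3$, it must accept if $\Delta_d(f)=0$ and reject if $\Delta_d(f)>\varepsilon$.

Matulef, O'Donnell, Rubinfeld and Servedio [13] showed that halfspaces ($d=1$) can be tested with $\mathrm{poly}(1/\varepsilon)$ queries, whatever the value of $n$. For $d\ge2$, the reduction of testing to learning [9] gives a tester with about $n^d/\varepsilon$ queries. To our knowledge, it has remained open whether any bound independent of $n$ holds, already for $d=2$. The closest structural result is due to Diakonikolas and Kane [4]. They proved that the coefficients of order at most $d$ determine an element of $\mathscr P_d$ robustly and in a dimension-free way, with bounds that are far from polynomial.

We settle the question for every $d$, with a polynomial bound. The strategy has a parallel in the work of Nourdin, Peccati and Reinert [17] on homogeneous sums. They move a problem to a model space where it becomes tractable. The cost of the move is controlled by contractions of the kernels, by hypercontractivity, and by the replacement of low-influence variables one at a time, as in [15]. Their model space is Gaussian. Ours is a cube of bounded dimension.

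### 1.2. The approach

**Definition 1.1 (Random minors).** Fix $m\ge1$. Let $h:[n]\to[m]$ and $s\in\Omega_n$ be independent and uniform. The pair $\pi=(h,s)$ defines a map $\pi:\Omega_m\to\Omega_n$ by
$$\pi(y)_i=s_i\,y_{h(i)}.$$
We call $f\circ\pi$ a *random minor* of $f$, and the elements of $[m]$ *buckets*.

Such identifications are familiar from the testing of juntas [7] and of exact polynomials [2]; see [8] for a Gaussian analogue. A minor of a function in $\mathscr P_d$ belongs to $\mathscr P_d$, and membership on $\Omega_m$ can be checked by linear programming. The difficulty is to go back, that is, to assemble the polynomials attached to different minors into one polynomial on $\Omega_n$. This rests on two facts.

**Fact 1.** A polynomial of degree $d$ is rarely much smaller than its conditional $L^2$ norm, given a suitable *fixed* set of polynomially many coordinates (Theorem 3.1). Moreover, these conditional norms may be taken from a finite list that does not depend on the dimension (Proposition 3.3).

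**Fact 2.** Random minors approximately preserve the low-order chaotic components of smooth functions. This remains true after conditioning on an event of exponentially small probability, once a few variables have been pinned (Section 4).

### 1.3. Universality

**Theorem 1.2 (Universality of random minors).** *For every $d\ge1$ there is a constant $C=C(d)$ with the following property. Let $0<\varepsilon\le1/2$, $m\ge\varepsilon^{-C}$ and $n\ge1$. Then, for every $f:\Omega_n\to\{-1,1\}$,*
$$\Delta_d(f)>\varepsilon\quad\Longrightarrow\quad E\,\Delta_d(f\circ\pi)\ge\varepsilon^{C}.$$

In the other direction, $E\,\Delta_d(f\circ\pi)\le\Delta_d(f)$ for every $m$, because $\pi(y)$ is uniform on $\Omega_n$.

**Theorem 1.3 (Testability).** *For every $d\ge1$ there is a constant $C'=C'(d)$ such that, for all $n\ge 1$ and $0<\varepsilon\le1/2$, the class $\mathscr P_d$ has an $\varepsilon$-tester making at most $\varepsilon^{-C'}$ queries. The tester is nonadaptive, accepts every $f\in\mathscr P_d$ with probability one, and runs in time polynomial in $n$ and $1/\varepsilon$.*

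**Remark 1.4.**

1. No assumption is made on the influences of $f$, or on the size of the coefficients of the polynomials.
2. Each query is uniformly distributed. Hence the tester also accepts, with probability at least $2/3$, every $f$ with $\Delta_d(f)\le\varepsilon^{C'}/3$. We do not claim an additive approximation of $\Delta_d(f)$.
3. The exponents given by the proof grow quickly with $d$. We have not tried to optimize them.

### 1.4. The role of contractions

Substitute $x=\pi(y)$ in a homogeneous sum $\sum_{|T|=j}c_T\prod_{i\in T}x_i$. A monomial whose indices fall into distinct buckets keeps its order. When two indices share a bucket, the corresponding factors cancel. The kernel is then summed along a diagonal, and the order drops.

These diagonal contractions are the only way in which a high-order component of a function can correlate with a low-degree polynomial on $\Omega_m$. They are not the contractions of two kernels used in [17], but they play the same part: once they are small, the transfer between the two spaces goes through. Lemma 4.1 shows that their contribution at order $j$ decays geometrically in $j$, fast enough to absorb the hypercontractivity constants.

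### 1.5. Example: Revisiting halfspaces

The tester of [13] estimates low-order Fourier coefficients and has two-sided error. For $d=1$, Theorem 1.3 gives a tester that rejects only when it holds a certificate, namely $\mathrm{poly}(1/\varepsilon)$ labelled points that no hyperplane separates.

### 1.6. Two counterexamples

*"Restrictions cannot replace identifications."* Let $f$ be the product of $d+1$ majorities on disjoint blocks of odd length $\ell$. It is orthogonal to all polynomials of degree at most $d$. For such a polynomial $p$ without zeros, $E[|p|\mathbf 1_{f\ne\operatorname{sgn}p}]=E|p|/2$. By (2.1) below and Cauchy–Schwarz, $\Delta_d(f)\ge 81^{-d}/64$. Yet, if all but $m$ coordinates are fixed at random, $f$ becomes constant with probability tending to one as $\ell\to\infty$.

*"One normalization is not enough."* If $p=1+x_1+tx_2$ with $t>0$ tiny, then $|p|=t$ on half of the cube. An error that is small compared with $\|p\|_2$ may destroy all the signs there. We must therefore normalize separately on subcubes, and select minors that share the same normalizations. This selection may have exponentially small probability, whereas the function $x_1x_2$ already becomes constant with probability $1/m$. This is why some variables have to be pinned.

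## 2. Walsh chaos

We refer to [18] for background. From now on $d$ is fixed, and $C$ denotes a positive constant that depends only on $d$ and may change from line to line. We write $\Omega_N=\{-1,1\}^N$ also when $N$ is a finite set.

Every real function on a cube has an expansion $\psi=\sum_T\hat\psi(T)x^T$, where $x^T=\prod_{i\in T}x_i$. Put
$$U_\rho\psi=\sum_T\rho^{|T|}\hat\psi(T)x^T,\qquad \partial_i\psi=\sum_{T\ni i}\hat\psi(T)x^{T\setminus\{i\}}.$$
For $0\le\rho\le1$, the operator $U_\rho$ averages over a *$\rho$-correlated copy* of $x$, obtained by flipping each coordinate independently with probability $(1-\rho)/2$. The *influence* of $i$ is $\|\partial_i\psi\|_2^2$.

For Boolean $f$, let $\mathrm{NS}_\kappa(f)=\frac12(1-\langle f,U_{1-2\kappa}f\rangle)$. This is the probability that $f$ changes when each coordinate is flipped with probability $\kappa$. It is nondecreasing in $\kappa\in[0,1/2]$.

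**Proposition 2.1 (Hypercontractivity [3]).** *For $q\ge2$ and vectors $v_T$ of a Euclidean space,*
$$\Big(E\Big|\sum_Tv_Tx^T\Big|^q\Big)^{2/q}\le\sum_T(q-1)^{|T|}|v_T|^2.$$

The vector form follows from the scalar one by Minkowski's inequality in $L^{q/2}$. Taking $q=4$ and applying the Paley–Zygmund inequality, one gets
$$P\big(|p|\ge\|p\|_2/2\big)\ge 9^{-d}/2\qquad\text{if }\deg p\le d.\tag{2.1}$$

**Proposition 2.2 (Average sensitivity [5, 12]).** *There is $c=c(d)\in(0,1)$ such that, for all $r\ge1$ and $g\in\mathscr P_{2d}$ on $\Omega_r$,*
$$\sum_{i=1}^rP\big(g(x)\ne g(x^{i})\big)\le c^{-1}r^{1-c},$$
*where $x^i$ is $x$ with the $i$th coordinate flipped.*

The proofs of this bound use the invariance principle of [15]. The optimal order $d\sqrt r$ has recently been obtained in [19] (see also [11]), but we shall not need it. The next consequence is standard and goes back to Peres [20].

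**Corollary 2.3.** *Let $g\in\mathscr P_{2d}$, let $B_1,\dots,B_r$ be disjoint sets of coordinates, and let $x^{(l)}$ be obtained from $x$ by resampling the coordinates in $B_l$. Then*
$$\sum_{l=1}^rP\big(g(x)\ne g(x^{(l)})\big)\le c^{-1}r^{1-c}.\tag{2.2}$$
*Moreover, $\mathrm{NS}_\kappa(g)\le c^{-1}(4\kappa)^c$ for $0<\kappa\le1/4$.*

*Proof.* Take two independent uniform points. For $z\in\Omega_r$, use the first or the second point on $B_l$ according to the sign $z_l$, and the first point elsewhere. As a function of $z$, the value of $g$ is in $\mathscr P_{2d}$. Applying Proposition 2.2 and averaging gives (2.2). For the second claim, take $r=\lfloor1/(2\kappa)\rfloor$, and let each coordinate independently join any given one of the $r$ blocks with probability $2\kappa$. ∎

## 3. Small values of homogeneous sums

### 3.1. Conditioning on a fixed set of coordinates

For a set $W$ of coordinates, write $\|p\|_W=E[p^2\mid x_W]^{1/2}$. This is a function of $x_W$. The regularity lemmas of [6, 12] describe a polynomial on the leaves of a shallow decision tree, which may involve exponentially many coordinates. We need a single set of polynomial size.

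**Theorem 3.1.** *Let $0<\varepsilon\le1/2$. For every polynomial $p$ of degree at most $d$ on a cube, there is a set $W$ with $|W|\le\varepsilon^{-C}$ such that*
$$P\big(|p|<\varepsilon^C\|p\|_W\big)\le\varepsilon.$$

The proof removes one order at a time. Step 3 of the next lemma is the block argument of Meka, Nguyen and Vu [14].

**Lemma 3.2.** *Let $0<\eta\le1/2$ and $1\le j\le d$. Let $g$ have degree at most $d$, and suppose that each of its monomials has at most $j$ variables outside a set $J$. For $T\cap J=\emptyset$ with $|T|=j$, let $c_T(x_J)$ be the coefficient of $x^T$. Then there is $J'\supset J$ with*
$$|J'|\le|J|+\eta^{-C}(|J|+1)^d$$
*such that $\beta=\big(\sum_{T\cap J'=\emptyset}c_T(x_J)^2\big)^{1/2}$ satisfies $P(|g|<\eta^C\beta)\le\eta$.*

*Proof.* Let $r$ be an integer to be chosen, and put $\lambda=(4r)^{-d}/2$ and $\tau=\lambda^2/(8d)$. All sets $T$ below have size $j$ and avoid $J$.

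*Step 1: Removing the influential variables of all subcubes at once.* Each $c_T$ is a polynomial in $x_J$ of degree at most $d$. Identify it with its vector of coefficients in $\mathbb R^K$, where $K\le(|J|+1)^d$.

Let $Z_0$ be the complement of $J$. Given $Z_{l-1}$, consider the positive semidefinite matrices
$$G=\sum_{T\subset Z_{l-1}}c_Tc_T^{\top},\qquad G_i=\sum_{i\in T\subset Z_{l-1}}c_Tc_T^{\top}.$$
Put $\ell_i=\operatorname{tr}(G^+G_i)$, where $G^+$ is the pseudoinverse. Since $\sum_iG_i=jG$, we have $\sum_i\ell_i\le dK$. Since the range of $G_i$ lies in that of $G$, we also have $G_i\preceq\ell_iG$. Define
$$A_l=\{i\in Z_{l-1}:\ell_i>\tau\},\qquad Z_l=Z_{l-1}\setminus A_l,\qquad J'=J\cup A_1\cup\dots\cup A_r.$$
Then $|J'|\le|J|+rdK/\tau$.

From now on, fix $x_J$. Write $\omega(T)=c_T(x_J)^2$ and $\mu_l=\sum_{T\subset Z_l}\omega(T)$. Thus $\mu_0\ge\dots\ge\mu_r=\beta^2$, and we may assume $\beta>0$. By construction,
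$$\sum_{i\in T\subset Z_{l-1}}\omega(T)\le\tau\mu_{l-1}\qquad\text{for every } i\in Z_l.\tag{3.1}$$

*Step 2: Finding disjoint blocks.* Colour the elements of $Z_0$ independently with colours in $[r]$. An element of $A_l$ receives the colour $l$ with probability $1/2$, and otherwise a uniform colour. The elements of $Z_r$ receive a uniform colour. Let $B_l$ be the $l$th colour class, and put
$$X_l=\sum_{T\subset Z_{l-1}\cap B_l}\omega(T),\qquad Y_l=\sum_{T\subset Z_{l-1},\ T\cap A_l\subset B_l}\omega(T).$$
We have $0\le Y_l\le\mu_{l-1}$ and $EY_l\ge2^{-d}\mu_{l-1}$. Hence $Y_l\ge2^{-d-1}\mu_{l-1}$ with probability at least $2^{-d-1}$.

Condition on a colouring of $A_l$ for which this holds. The conditional mean of $X_l$ is at least $(2r)^{-d}Y_l\ge\lambda\mu_{l-1}$. Two terms of $X_l$ are conditionally independent unless their sets share an element of $Z_l$. By (3.1), the conditional variance is therefore at most $d\tau\mu_{l-1}^2$. Chebyshev's inequality now gives
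$$P(X_l\ge\lambda\mu_{l-1}/2)\ge2^{-d-2}.$$
Consequently, for some colouring there are $r'\ge2^{-d-2}r$ disjoint blocks $B_l$ with
$$\sum_{T\subset B_l}\omega(T)\ge b^2:=\lambda\beta^2/2.$$

*Step 3: Conclusion.* Fix all the variables outside one of these blocks. The coefficients of order $j$ of the restricted polynomial are the numbers $c_T(x_J)$, so its norm is at least $b$. By (2.1), resampling the block gives $|g|\ge b/2$ with conditional probability at least $9^{-d}/2$. Apply (2.2) to $\operatorname{sgn}(g^2-b^2/4)$ to obtain
$$r'\,\frac{9^{-d}}2\,P\big(|g|<b/2\mid x_J\big)\le c^{-1}(r')^{1-c}.$$
A choice of $r\le\eta^{-C}$ makes this probability at most $\eta$. With this choice, $1/\tau\le\eta^{-C}$ and $b/2\ge\eta^C\beta$. ∎

*Proof of Theorem 3.1.* Put $\eta=\varepsilon/(3d)$, $g_d=p$ and $J_d=\emptyset$. For $j=d,\dots,1$, apply Lemma 3.2 to $g_j$ and $J_j$. Call the resulting objects $J_{j-1}$ and $\beta_j$, and set
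$$e_j=\sum_{|T|=j,\ T\cap J_{j-1}=\emptyset}c_T(x_{J_j})\,x^T,\qquad g_{j-1}=g_j-e_j.$$
Each monomial of $g_{j-1}$ has at most $j-1$ variables outside $J_{j-1}$, so the construction can continue. The set $W=J_0$ has size at most $\varepsilon^{-C}$, and $g_0$ depends only on $x_W$.

Since $E[e_j^2\mid x_{J_j}]=\beta_j^2$, Markov's inequality and Lemma 3.2 show that, outside an event of probability $3d\eta=\varepsilon$, we have for every $j$
$$|g_j|\ge\eta^C\beta_j,\qquad\max\{|e_j|,\|e_j\|_W\}\le\eta^{-1/2}\beta_j.$$
With $\Lambda=1+\eta^{-C-1/2}$, it follows that $|g_{j-1}|\le\Lambda|g_j|$ and $\|e_j\|_W\le(\Lambda-1)|g_j|$. Therefore
$$\|p\|_W\le|g_0|+\sum_j\|e_j\|_W\le2\Lambda^d|p|.\qquad∎$$

### 3.2. Finitely many systems of scales

The ratios between the values of $\|p\|_W$ can be arbitrary. We reduce them to a finite list by the linear programming argument that bounds the weights of a threshold gate [16].

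**Proposition 3.3.** *Fix a set $W$ of coordinates and $0<\xi\le1/2$, and put $K=(|W|+1)^d$. There is a family $\mathscr T$ of positive functions on $\Omega_W$, with $\log|\mathscr T|\le CK^4\log(K/\xi)$, having the following property. For every $p$ of degree at most $d$ without zeros, there is $\tilde p$ of degree at most $d$ such that*
$$\|\tilde p\|_W\in\mathscr T\qquad\text{and}\qquad\Big\|\frac{\tilde p}{\|\tilde p\|_W}-\frac p{\|p\|_W}\Big\|_2\le\xi.$$

*Proof.* Write $p=\sum_Ia^Ic_I$, where $a=x_W$, the sum runs over $I\subset W$ with $|I|\le d$, and $c_I$ is a polynomial of degree at most $d-|I|$ in the other variables. Orthonormalize the $c_I$ in order of decreasing $|I|$, obtaining at most $K$ polynomials $e_l$.

Consider the matrices $M=(M_{I,l})$ that vanish unless $|I|+\deg e_l\le d$. Each of them defines a polynomial of degree at most $d$,
$$p_M=\sum_lv_{a,l}(M)\,e_l,\qquad v_{a,l}(M)=\sum_Ia^IM_{I,l}.$$
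We have $\|p_M\|_W(a)=|v_a(M)|$, and $p=p_{M_0}$ for some $M_0$.

For each $a$, choose an index $l(a)$ maximizing $|v_{a,l}(M_0)|$. Let $z_a(M)=\pm v_{a,l(a)}(M)$, with the sign chosen so that $z_a(M_0)>0$. Put $D=\lceil4\sqrt K/\xi\rceil$, and let $w_{a,l}$ be an integer nearest to $Dv_{a,l}(M_0)/z_a(M_0)$. Consider the system
$$z_a(M)\ge1,\qquad|Dv_{a,l}(M)-w_{a,l}\,z_a(M)|\le z_a(M)\qquad\text{for all }a,l.$$
A large multiple of $M_0$ solves it. It consists of linear inequalities in at most $K^2$ unknowns, with integer coefficients bounded by $3D$.

Apply Cramer's rule on a minimal face of the solution set, and multiply by the absolute value of the determinant. This produces an integer solution $M$ with entries bounded by $(3DK^2)^{K^2}$.

The vectors $v_a(M)/z_a(M)$ and $v_a(M_0)/z_a(M_0)$ differ by at most $2/D$ in each coordinate, and the second has norm at least one. Their directions thus differ by at most $4\sqrt K/D\le\xi$. Take $\tilde p=p_M$. Finally, let $\mathscr T$ consist of the positive functions $a\mapsto|v_a(M)|$ arising from integer matrices with at most $K$ columns and the above bound on their entries. ∎

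## 4. Low influences and proximity of minors

Throughout this section, $H\ge2$ and $w\ge0$ are integers and $0<\delta<1$. We set
$$q=3H,\qquad k=\max\{d,\lceil2H/\delta\rceil\},\qquad\theta=4q\Big(\frac{k+w}m\Big)^{1/(d+2)},\tag{4.1}$$
and we assume that $\theta\le1$.

Let $\pi=(h,s)$ be a minor map into $\Omega_N$. A law $\nu$ for $\pi$ is called *spread* if it satisfies two conditions:

- its density with respect to the uniform law $P$ is at most $e^H$;
- $\nu(A)\le2^{|T|}P(A)$ whenever the event $A$ depends only on $\pi_T=(h(i),s_i)_{i\in T}$.

The uniform law is spread.

### 4.1. Bounds on contractions

Fix $V\subset[m]$ with $|V|\le w$, fix $a\in\Omega_V$, and write $y=(a,y')$. For $\psi:\Omega_N\to\mathbb R$ and $0\le\varrho\le e^{-\delta}$, we have
$$(U_\varrho\psi)(\pi(y))=\sum_{T\subset N}\varrho^{|T|}\hat\psi(T)\,s^T\prod_{i\in T}y_{h(i)}.\tag{4.2}$$
Call $T$ *clean* if $h$ is injective on $T$ and $h(T)\cap V=\emptyset$. Call $T$ *contracted* if it is not clean and $\prod_{i\in T}y_{h(i)}$ has degree at most $d$ in $y'$.

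Let $R$ be the $L^2(y')$ norm of the part of (4.2) indexed by contracted sets with $|T|\le k$. Let $R'$ be the $L^2(y')$ norm of the part indexed by all sets with $|T|>k$. For a polynomial $p(y')$ of degree at most $d$, define its *lift*
$$(L_\pi p)(x)=\sum_{T\text{ clean}}\varrho^{|T|}s^T\,\hat p(h(T))\,x^T.\tag{4.3}$$
The sets with $|T|\le k$ that are neither clean nor contracted give terms orthogonal to $p$. Hence
$$\Big|E_{y'}\big[(U_\varrho\psi)(\pi(y))\,p(y')\big]-\langle\psi,L_\pi p\rangle\Big|\le(R+R')\,\|p\|_2.\tag{4.4}$$

**Lemma 4.1.** *Put $\Gamma(h)=\sum q^{|T|}\hat\psi(T)^2$, the sum being over the contracted sets with $|T|\le k$.*

1. *For every $h$, $(E_sR^q)^{2/q}\le\Gamma(h)$ and $E_sR'^2\le e^{-4H}\|\psi\|_2^2$.*
2. *If $\nu$ is spread, then $E_\nu\Gamma\le\theta\|\psi\|_2^2$.*
3. *If $\nu$ is spread, then $\big(E_\nu(R+R')^2\big)^{1/2}\le(3\sqrt\theta+e^{-H})\|\psi\|_2$.*

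*Proof.* Point 1 follows from Proposition 2.1 and Parseval's identity, both applied in the variable $s$.

For Point 2, let $|T|=j\in[1,k]$, and reveal the values of $h$ on $T$ one at a time. Call an element *old* if it falls into $V$ or into a bucket already visited. Under $P$, each element is old with conditional probability at most $(k+w)/m$.

Suppose that $T$ is contracted and has $o$ old elements. Then $o\ge1$. Exactly $j-o$ buckets outside $V$ are visited. At most $d$ of them are visited an odd number of times, and each of the others contains an old element. Thus $j-o\le d+o$. Together with $o\ge1$, this gives $o\ge j/(d+2)$.

A union bound over the set of old elements yields
$$q^j\,\nu(T\text{ contracted})\le q^j\,2^j\,2^j\Big(\frac{k+w}m\Big)^{j/(d+2)}=\theta^j\le\theta,$$
which proves Point 2.

For Point 3, Point 1 gives $E_s[R^2\mathbf 1_{R>e\sqrt\Gamma}]\le e^{2-q}\Gamma$. Therefore
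$$E_\nu R^2\le e^2E_\nu\Gamma+e^{H+2-q}E\,\Gamma\le9\theta\|\psi\|_2^2.$$
Also, $E_\nu R'^2\le e^{-3H}\|\psi\|_2^2$. ∎

### 4.2. Stable identifications

Let $f$ be a Boolean function on $\Omega_n$ and let $0<\zeta<1$. Put
$$\rho=e^{-\delta},\qquad F=U_{\rho^2}f,\qquad\psi_j=|\partial_jU_\rho f|.$$
Then
$$|\partial_jF|\le U_\rho\psi_j,\qquad\sum_j\|\psi_j\|_2^2=\sum_T|T|\rho^{2|T|}\hat f(T)^2\le1/\delta.\tag{4.5}$$
Call $j$ *light* if $\|\psi_j\|_2\le\zeta/2$, and *heavy* otherwise. There are at most $4/(\delta\zeta^2)$ heavy coordinates. Write
$$I_j(h,s)=E_y|\partial_jF|(\pi(y)).$$
We say that $h$ is *stable* if it is injective on the heavy coordinates and
$$P_s\big(I_j(h,s)>\zeta\big)\le e^{-2H}\qquad\text{for every light }j.$$

**Lemma 4.2.** *The probability that $h$ is not stable is at most*
$$\frac{16}{\delta^2\zeta^4m}+\frac{120\,\theta}{\delta\zeta^2}.$$

*Proof.* The first term bounds the probability of a collision between heavy coordinates.

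Apply Section 4.1 to each $\psi_j$, with $V=\emptyset$, $\varrho=\rho$ and $p=1$. For light $j$, (4.4) and (4.5) give $I_j\le\zeta/2+R_j+R'_j$. By Lemma 4.1, $E\sum_j\Gamma_j\le\theta/\delta$. So, outside an event whose probability is bounded by the second term, $\Gamma_j(h)\le(\zeta/4e)^2$ for every $j$. For such an $h$ and every light $j$, Markov's inequality gives
$$P_s(R_j>\zeta/4)+P_s(R'_j>\zeta/4)\le e^{-3H}+4e^{-4H}\le e^{-2H}.\qquad∎$$

### 4.3. Pinning

The next lemma is the density increment argument used, for instance, in [10] and [1].

**Lemma 4.3.** *Let $\mathscr H$ be a set of minor maps into $\Omega_n$ with $P(\mathscr H)\ge e^{-H}$. There are a set $J\subset[n]$ with $|J|\le2H$ and a value $v$ of $\pi_J$ such that $\nu=P(\,\cdot\mid\mathscr H,\ \pi_J=v)$ has the following properties.*

1. *The law of $\pi_{[n]\setminus J}$ under $\nu$ is spread.*
2. *The law $\nu$ has density at most $e^H$ with respect to the law under which $h_J$ is prescribed by $v$, while $s$ and the other values of $h$ are uniform and independent.*

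*Proof.* Choose $(J,v)$ maximizing $2^{-|J|}P(\mathscr H\mid\pi_J=v)$. Comparison with $J=\emptyset$ gives
$$P(\mathscr H\mid\pi_J=v)\ge2^{|J|}e^{-H}.$$
This implies $|J|\le2H$ and both density bounds. If $T\cap J=\emptyset$ and $v'$ is a value of $\pi_T$, maximality gives
$$\frac{\nu(\pi_T=v')}{P(\pi_T=v')}=\frac{P(\mathscr H\mid\pi_J=v,\ \pi_T=v')}{P(\mathscr H\mid\pi_J=v)}\le2^{|T|}.\qquad∎$$

## 5. Proofs of the main results

### 5.1. Proof of Theorem 1.2

The proof is divided into six steps.

*Step 1: Choice of the parameters.* Theorem 3.1 provides $L\le\varepsilon^{-C}$ and $\gamma\in[\varepsilon^C,1]$ such that every $p$ of degree at most $d$ admits a set $W$ with
$$|W|\le L,\qquad P\big(|p|<2\gamma\|p\|_W\big)\le\varepsilon/20.\tag{5.1}$$
Set
$$\xi=\gamma\varepsilon/100,\qquad\alpha=\xi^2,\qquad\eta=\alpha/100.$$
Choose $\delta\in[\varepsilon^C,1/16]$ such that $4c^{-1}(8\delta)^c\le\alpha/50$.

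A *type* is a pair $(W,t)$, where $W\subset[m]$, $|W|\le L$, and $t$ belongs to the family $\mathscr T$ of Proposition 3.3 for $W$ and $\xi$. Choose an integer $H$ with $2\le H\le\varepsilon^{-C}\log m$ such that $e^H$ is at least twice the number of types, and $e^H\ge16H/\alpha$. Put
$$\zeta=\alpha/(16H),\qquad w=L+2H,$$
and define $q,k,\theta$ by (4.1). Note that $e^{-H}\le\zeta$.

The quantities $H$, $k$, $w$ and $1/\zeta$ are at most $\varepsilon^{-C}\log m$. Hence, if $m\ge\varepsilon^{-C_1}$ with $C_1=C_1(d)$ large enough,
$$m\delta\ge4,\qquad3\sqrt\theta+e^{-H}\le\xi,\qquad P(h\text{ is not stable})\le1/4.\tag{5.2}$$
We assume that $E\,\Delta_d(f\circ\pi)\le\eta$, and we prove that $\Delta_d(f)<\varepsilon$. Since $\eta\ge\varepsilon^C$, this gives the theorem.

*Step 2: The function $f$ is close to $F=U_{\rho^2}f$.* Let $\tilde y$ be obtained from a uniform $y\in\Omega_m$ by flipping each coordinate with probability $2\delta$. By Corollary 2.3,
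$$P\big(f(\pi(y))\ne f(\pi(\tilde y))\big)\le2\eta+c^{-1}(8\delta)^c.$$
Given $(y,\tilde y)$, the probability of this event is $\mathrm{NS}_\kappa(f)$, where $\kappa$ is the fraction of flipped buckets. By Chebyshev's inequality and (5.2), $\kappa\in[\delta,1/2]$ with probability at least $1/2$. Since $(1-\rho^2)/2\le\delta$, we obtain
$$E|f-F|=1-\langle f,F\rangle\le2\,\mathrm{NS}_\delta(f)\le8\eta+4c^{-1}(8\delta)^c\le\alpha/10.\tag{5.3}$$

*Step 3: Selecting minors of the same type.* Call $\pi$ *good* if $h$ is stable and
$$\Delta_d(f\circ\pi)\le\alpha,\qquad E_y|f-F|(\pi(y))\le\alpha/2.\tag{5.4}$$
By (5.2), (5.3) and Markov's inequality, $\pi$ is good with probability at least $1/2$.

For a good $\pi$, choose a polynomial $p$ of degree at most $d$ on $\Omega_m$, without zeros, such that $P(f\circ\pi\ne\operatorname{sgn}p)\le\alpha$. Choose $W$ as in (5.1), and let $p_\pi=\tilde p$ be given by Proposition 3.3. Put $t=\|p_\pi\|_W$ and $u_\pi=p_\pi/t$.

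The function $u_\pi$ is within $\xi$ of $p/\|p\|_W$ in $L^2$, and both have norm one. Writing $z_-=\max\{-z,0\}$, we get from Cauchy–Schwarz and Chebyshev's inequality that
$$E_y\big(f(\pi(y))\,u_\pi(y)\big)_-\le2\xi,\tag{5.5}$$
$$P_y\big(f(\pi(y))\,u_\pi(y)<\gamma\big)\le\frac\varepsilon{20}+\alpha+\frac{\xi^2}{\gamma^2}\le\frac\varepsilon{10}.\tag{5.6}$$

By the choice of $H$, some type $(W,t)$ is shared by a set $\mathscr H$ of good maps with $P(\mathscr H)\ge e^{-H}$. Let $J$ and $\nu$ be given by Lemma 4.3. Write $J_1$ and $J_2$ for the heavy and the light elements of $J$, and put
$$N=[n]\setminus J,\qquad V=W\cup h(J_1).$$
Under $\nu$, the values of $h$ and $s$ on $J$ are fixed. Thus $V$ is deterministic, and $|V|\le w$. By stability, $h$ is injective on $J_1$.

*Step 4: Replacing the light pinned variables.* Several variables of $J_2$ may be tied to one another or to a heavy variable. We replace them, one at a time, by fresh random signs.

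Let $\bar F$ be the average of $F$ over $x_{J_2}$. Thus $\bar F(x)=E_zF(zx)$, where $z$ is uniform on the coordinates of $J_2$, equals $1$ elsewhere, and multiplies $x$ coordinatewise. Let $z^{(j)}$ agree with $z$ on the coordinates smaller than $j$, and equal $1$ on the others. Telescoping gives
$$E_y|F-\bar F|(\pi(y))\le2\sum_{j\in J_2}E_z\,I_j(h,z^{(j)}s).$$
Multiplication by $z^{(j)}$ preserves the uniform law of $s$, and $\nu$ charges only stable maps $h$. By Point 2 of Lemma 4.3, for every fixed $z$,
$$\nu\big(I_j(h,z^{(j)}s)>\zeta\big)\le e^He^{-2H}\le\zeta.$$
As $I_j\le1$ and $|J_2|\le2H$, it follows that $E_\nu E_y|F-\bar F|(\pi(y))\le8H\zeta=\alpha/2$. Together with (5.4), this yields
$$E_\nu E_y\big[1-f\bar F\big](\pi(y))\le\alpha.\tag{5.7}$$

Let $\Phi(x_{J_1},x_N)$ be obtained from $f$ by averaging over $x_{J_2}$ and applying $U_{\rho^2}$ in the coordinates of $J_1$ only. Then $|\Phi|\le1$, and applying $U_{\rho^2}$ to $\Phi$ in the coordinates of $N$ gives $\bar F$.

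Put $\sigma=\operatorname{sgn}\Phi$. For $b\in\{-1,1\}$, we have $\mathbf 1_{\sigma\ne b}\le1-b\Phi$. The Walsh expansions show that
$$\langle f,\Phi\rangle\ge\langle f,\bar F\rangle,\qquad\|F-\bar F\|_2^2\le\sum_{j\in J_2}\|\partial_jF\|_2^2\le2H\zeta^2.$$
By (5.3), under the uniform measure on $\Omega_n$,
$$P(f\ne\sigma)\le\alpha/10+\sqrt{2H}\,\zeta\le\alpha.\tag{5.8}$$

*Step 5: Lifting the polynomials.* Write $y=(a,y')$ with $a\in\Omega_V$. Under $\nu$, the coordinates $\pi(y)_i=s_ia_{h(i)}$, $i\in J_1$, are fixed signs times distinct coordinates of $a$. We may therefore regard $\Phi$ and $\sigma$ as functions of $(a,x)\in\Omega_V\times\Omega_N$, and $t$ as a function of $a$.

Apply Section 4.1 to $\pi_N$, with $\varrho=\rho^2$, and define
$$Q(a,x)=E_\nu\big[L_{\pi_N}\big(p_\pi(a,\cdot)\big)(x)\big].$$
A Walsh coefficient of order $j$ of $p_\pi(a,\cdot)$ is a polynomial in $a$ of degree at most $d-j$. By (4.3), $Q$ has total degree at most $d$.

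Consider the following experiment, with expectation $\mathbf E$ and probability $\mathbf P$. Draw $\pi$ from $\nu$, draw $y=(a,y')$ uniformly and independently, and let $X\in\Omega_N$ be a $\rho^2$-correlated copy of $\pi(y)_N$. We abbreviate $b=f(\pi(y))$ and $u=u_\pi(y)$. By (5.7),
$$\mathbf P\big(\sigma(a,X)\ne b\big)\le\alpha.\tag{5.9}$$

Let $\psi:\Omega_V\times\Omega_N\to[-1,1]$. For each $a$, apply (4.4) to $\psi(a,\cdot)$ and $p_\pi(a,\cdot)$, and divide by $t(a)$. This divisor does not depend on $\pi$, which is the purpose of Step 3. Now average over $a$ and $\pi$. Using Cauchy–Schwarz, $\mathbf Eu^2=1$, Point 3 of Lemma 4.1 and (5.2), we find
$$\big|\mathbf E[\psi(a,X)\,u]-E[\psi\,Q/t]\big|\le\xi.\tag{5.10}$$
Here $E$ refers to the uniform measure on $\Omega_V\times\Omega_N$. The same argument with the constant polynomial $1$ gives
$$\big|\mathbf E\,\psi(a,X)-E\psi\big|\le\xi.\tag{5.11}$$

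*Step 6: Conclusion.* Let $B=\{\sigma\ne\operatorname{sgn}Q\}$ and $\psi=\sigma\mathbf 1_B$. Then $\psi Q\le0$ everywhere, so (5.10) gives $\mathbf E[\psi(a,X)u]\le\xi$. On the other hand, pointwise,
$$\psi(a,X)\,u\ge\gamma\mathbf 1_B(a,X)-\gamma\mathbf 1_{bu<\gamma}-(bu)_--2|u|\mathbf 1_{\sigma(a,X)\ne b}.$$
Take expectations. We bound the first term by (5.11), the next two by (5.6) and (5.5), and the last by (5.9) and Cauchy–Schwarz. This gives
$$\xi\ge\gamma\big(P(B)-\xi-\varepsilon/10\big)-4\xi.$$
Hence
$$P(B)\le\varepsilon/10+\xi+5\xi/\gamma<\varepsilon/5.$$

The function $\sigma$ does not depend on the coordinates of $a$ outside $h(J_1)$. Fix these coordinates so that the conditional probability of $B$ is less than $\varepsilon/5$. Then substitute $a_{h(i)}=s_ix_i$ for $i\in J_1$. This turns $Q$ into a polynomial on $\Omega_n$ of degree at most $d$, whose sign differs from $\sigma$ with probability less than $\varepsilon/5$. By (5.8), $\Delta_d(f)<\varepsilon/5+\alpha<\varepsilon$. ∎

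### 5.2. Proof of Theorem 1.3

Let $C$ be the constant of Theorem 1.2, and put $m=\lceil\varepsilon^{-C}\rceil$ and $\eta=\varepsilon^C$.

We first recall Chow's bound on the number of threshold functions. Let $g=\operatorname{sgn}p$, where $p$ has degree at most $d$ and no zero. If a Boolean function $g'$ has the same coefficients of order at most $d$ as $g$, then $E[(g-g')p]=0$. The integrand is nonnegative, so $g'=g$. Each coefficient takes at most $2^m+1$ values on $\Omega_m$. Thus $\mathscr P_d$ has at most $M=(2^m+1)^{(m+1)^d}$ elements in dimension $m$.

The tester performs $\lceil8/\eta\rceil$ independent rounds, each as follows.

1. Draw a random minor map $\pi$, and $r=\lceil(2/\eta)\log(2M)\rceil$ independent uniform points $y^1,\dots,y^r\in\Omega_m$.
2. Query $f$ at $\pi(y^1),\dots,\pi(y^r)$.
3. Reject if no polynomial $p$ of degree at most $d$ on $\Omega_m$ satisfies $f(\pi(y^l))\,p(y^l)\ge1$ for every $l$.

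It accepts if no round rejects. The queries are nonadaptive, their number is at most $\varepsilon^{-C'}$, and the third step is a linear program of size polynomial in $1/\varepsilon$.

If $f\in\mathscr P_d$, then $f\circ\pi\in\mathscr P_d$ for every $\pi$, so the tester always accepts.

Suppose that $\Delta_d(f)>\varepsilon$. By Theorem 1.2, $\Delta_d(f\circ\pi)\ge\eta/2$ with probability at least $\eta/2$. On this event, the probability that some element of $\mathscr P_d$ agrees with all $r$ labels is at most $M(1-\eta/2)^r\le1/2$. Each round therefore rejects with probability at least $\eta/4$. The tester rejects with probability at least $1-e^{-2}>2/3$. ∎
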